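\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[inner=3cm,outer=3cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbf M}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\dist}{dist}

\title[Non-variational equations of mean curvature type]{Harnack and Liouville theorems for non-variational equations of mean curvature type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study graphs whose second fundamental form satisfies a uniformly elliptic linear equation, with coefficients that depend on the normal. No variational structure is assumed, and the derivatives of the coefficients need not be small. In every dimension we prove a Harnack inequality, show that an entire graph lying in a half-space is a hyperplane, and bound the curvature in terms of the oscillation of the gradient function. The last estimate gives a Bernstein theorem for solutions with slowly growing gradient.
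\end{abstract}

\maketitle

\section{Introduction}

Let $\M\subset\R^{n+1}$, $n\ge2$, be the graph of a function $u$, with \emph{gradient function} $v=\sqrt{1+|Du|^2}$, unit normal $\nu=(-Du,1)/v$ and second fundamental form $h$. Our subject is the equation
\begin{equation}\label{eq}
\sum_{i,j=1}^n a^{ij}(\nu)\,u_{ij}=0,
\end{equation}
where $a(\nu)$ is a symmetric $(n+1)\times(n+1)$ matrix with $a(\nu)\nu=0$. If we write $a:h$ for $\trace(ah)$, it says that $a(\nu):h=0$ on $\M$. When $a(\nu)$ is uniformly positive on $\nu^\perp$, this is an \emph{equation of mean curvature type} \cite[Chapter 16]{GT}.

For $n=2$, such equations behave like the minimal surface equation. Gradient estimates, Harnack inequalities and Bernstein theorems were developed by Finn \cite{Finn}, Jenkins and Serrin \cite{JS1}, and Simon \cite{Simon77}, by methods special to surfaces.

In higher dimensions, Bombieri, De Giorgi and Miranda \cite{BDM} proved an interior gradient estimate for minimal graphs, from which it follows that a positive entire solution is constant. Their integral method extends to equations in divergence form \cite{LU,Simon76}, for which Trudinger proved Harnack inequalities \cite{Trudinger}. Caffarelli, Nirenberg and Spruck \cite{CNS} and Ecker and Huisken \cite{EH} showed that entire minimal graphs with slowly growing gradient are flat. Du and Yang \cite{DY} extended this to anisotropic area integrands close to the isotropic one. Recently Yang \cite{Yang} extended it to all elliptic integrands, settling a conjecture of Mooney and Yang.

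Much less is known without a variational structure. Savin's theorem \cite{Savin} gives interior estimates for \eqref{eq} when $u$ is small on \emph{both} sides. Korevaar's maximum principle argument \cite{Korevaar} needs no integration by parts, but it relies on the rotational invariance of the equation. Clutterbuck \cite{Clutterbuck} carried a maximum principle argument over to anisotropic mean curvature flow. Her local estimate requires the Cartan tensor, which is the derivative of the coefficients, to be small, and also requires a reflection symmetry. To our knowledge it has remained open, for $n\ge3$, whether solutions of \eqref{eq} satisfy a Harnack inequality, whether a positive entire solution must be constant, and whether slow growth of the gradient forces flatness. In this paper we answer these three questions affirmatively.

Fix $\Lambda\ge1$. For a unit vector $\nu$, let $\mathcal A(\nu)$ be the set of symmetric matrices that annihilate $\nu$ and have eigenvalues in $[\Lambda^{-1},\Lambda]$ on $\nu^\perp$. We assume two conditions throughout.

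\smallskip
\noindent\textbf{Ellipticity condition: }\emph{$a(\nu)\in\mathcal A(\nu)$ for every $\nu\in S^n$.}

\smallskip
\noindent\textbf{Bounded Cartan tensor condition: }\emph{$a$ is $C^1$ on $S^n$, and $|a(\nu)-a(\nu')|\le\Lambda|\nu-\nu'|$.}

\begin{example}
The minimal surface equation has $a=\Pi_\nu:=I-\nu\otimes\nu$. Stationary graphs for a uniformly elliptic $C^3$ area integrand $F$ have $a=FD^2F$. More generally one may take $a=\Pi_\nu B(\nu)\Pi_\nu$, for any $C^1$ field $B$ of positive definite matrices. In general this is not a multiple of the Hessian of an integrand.
\end{example}

Solutions are taken to be $C^3$. Balls in $\R^n$ are written $D_r$, and balls in $\R^{n+1}$ are written $B_r$. The constants in the following theorems depend only on $n$ and $\Lambda$.

\begin{theorem}[Harnack inequality]\label{harnack}
There are $\eps>0$ and $C$ with the following property. If $u\ge0$ solves \eqref{eq} in $D_R$ and $\inf_{D_{R/2}}u\le\eps R$, then
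\[
\sup_{D_{R/2}}u+R\sup_{D_{R/2}}|Du|\le C\inf_{D_{R/2}}u .
\]
\end{theorem}

No upper bound on $u$ is assumed. Some restriction on $\inf u/R$ is necessary even for minimal graphs, because of the solutions with infinite boundary values in \cite{JS2}.

\begin{theorem}[Half-space theorem]\label{halfspace}
There is $\eps>0$ with the following property. Let $u$ solve \eqref{eq} on $\R^n$. If $\langle X,e\rangle-\eps|X|$ is bounded above on $\M$ for some unit vector $e$, then $u$ is affine. In particular, an entire graph lying in a half-space is a hyperplane, and an entire solution bounded on one side is constant.
\end{theorem}

\begin{theorem}[Interior curvature estimate]\label{curvature}
There are $C$ and $N$ such that if $u$ solves \eqref{eq} in $D_R(x_0)$ and $X_0=(x_0,u(x_0))$, then
\[
|h(X_0)|\le\frac CR\left(\frac{\sup_{\M\cap B_R(X_0)}v}{v(X_0)}\right)^{N}.
\]
Consequently an entire solution with $|Du|=o\big((|x|+|u|)^{1/N}\big)$ as $|x|\to\infty$ is affine.
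\end{theorem}

For $n\ge4$ a growth condition cannot be dispensed with, by the examples of Mooney and Yang \cite{MY}. Our constants come from compactness and are not explicit. We do not obtain a gradient bound in Theorem \ref{harnack} when $\inf u/R$ is large.

The starting point is the device of \cite{Clutterbuck}. The Cartan tensor contributes a term that is linear in the curvature. By the Cauchy--Schwarz inequality, this can be traded against a good curvature term for an error that is quadratic in first derivatives. That error is then absorbed by the choice of a nonlinear barrier in the height. In \cite{Clutterbuck} the barrier also has to blow up, at the initial time and at the edge of a ball, and this is what restricts the size of the tensor. We use the device twice, in places where no such blow-up is needed. It is applied to the gradient function in Lemma \ref{gradient function}. In Lemma \ref{paraboloids} it is applied to the Jacobian of a contact map, and an exponential of the height absorbs the error exactly. The resulting sharp volume inequality takes the place of area comparison.

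Several other ideas are borrowed. Sliding test surfaces and measuring the contact set is Aleksandrov's method, in the form used by Cabr\'e \cite{Cabre} and Savin \cite{Savin}. It was applied to anisotropic minimal graphs in \cite{DMYZ}. We apply it to all vertical translates of the graph at once, so that the contact set has positive volume. The improvement of flatness follows the scheme of De Giorgi and Savin. Our saddle sets are a variant of White's $(m,h)$ sets \cite{White}, and the widening of a wedge by blowing up is modelled on an argument of Caffarelli \cite{Caffarelli}.

Section 2 collects the technical results. Theorems \ref{harnack} and \ref{halfspace} are proved in Section 3, and Theorem \ref{curvature} in Section 4.

\section{Some results regarding graphs and their translates}

Constants $c,C>0$ depend only on $n$ and $\Lambda$. On $\M$ we use the operator $\LL=a^{ij}\nabla_i\nabla_j$. Since $a:h=0$, a function $\psi$ on $\R^{n+1}$ satisfies
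\begin{equation}\label{ambient}
\LL\psi=a(\nu):D^2\psi .
\end{equation}

\begin{lemma}\label{gradient function}
There is $m=m(n,\Lambda)\ge1$ such that $\LL v^m\ge c|h|^2v^m$.
\end{lemma}

\begin{proof}
Let $\omega=1/v=\langle\nu,E\rangle$, where $E$ is the vertical unit vector. Take an orthonormal frame $e_i$ on $\M$, with $\nabla_i\nu=h_{ik}e_k$. By the Codazzi equation,
\[
\nabla_l\omega=h_{lk}\langle e_k,E\rangle,\qquad
\nabla_i\nabla_j\omega=\nabla_kh_{ij}\langle e_k,E\rangle-h_{ik}h_{jk}\,\omega .
\]
Differentiating $a:h=0$ gives $a^{ij}\nabla_kh_{ij}=-Q_l^{ij}h_{lk}h_{ij}$, where $Q_l=Da|_\nu(e_l)$ is the Cartan tensor. Therefore
\[
\LL\omega=-Q_l^{ij}h_{ij}\nabla_l\omega-a^{ij}h_{ik}h_{jk}\,\omega
\le C\frac{|\nabla\omega|^2}{\omega}-\frac{|h|^2\omega}{2\Lambda},
\]
by the Cauchy--Schwarz inequality. Now
\[
\LL\omega^{-m}=m\,\omega^{-m-1}\left(-\LL\omega+(m+1)\frac{a(\nabla\omega,\nabla\omega)}{\omega}\right),
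\]
and it suffices to take $m+1\ge C\Lambda$.
\end{proof}

We call $f\in C^2(U)$ a \emph{foliation} of the open set $U\subset\R^{n+1}$ if $Df$ never vanishes and
\[
a(\nu):D^2f=0,\qquad \nu=Df/|Df|,
\]
for some $a$ satisfying our two conditions. The level sets of $f$ are its \emph{leaves}. If $u$ solves \eqref{eq}, then $f(x,z)=z-u(x)$ is a foliation whose leaves are the vertical translates of $\M$. The class of foliations is preserved by adding a constant, changing sign, rigid motions and dilations.

Since $Df\ne0$, a foliation takes both signs near each of its zeros. For the same reason, its maximum over a compact set is attained on the boundary, and the corresponding leaf misses the interior.

\begin{lemma}\label{density}
If $f$ is a foliation of $B_{2r}(X)$ and $f(X)=0$, then each of the sets $\{f>0\}$ and $\{f<0\}$ has volume at least $cr^{n+1}$ in $B_{2r}(X)$.
\end{lemma}

\begin{proof}
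Let $Y\in B_r(X)$. The maximum of $f$ on $\overline{B_r(Y)}$ is positive, and is attained at a boundary point $Z$. There $Y=Z-r\nu(Z)$, and the second fundamental form of the leaf satisfies $h\le I/r$. As $a:h=0$, it follows that $|h|\le C/r$.

The derivative $D\nu$ takes values in $\nu^\perp$ and restricts to $h$ on $\nu^\perp$. So the map $Z\mapsto Z-r\nu(Z)$ has Jacobian $\det(I-rh)$, which is bounded by $C$ at these points. The area formula gives $|B_r|\le C|\{f>0\}\cap B_{2r}(X)|$. The same applies to $-f$.
\end{proof}

From now on $(x,y)\in\R^n\times\R$ denotes any system of orthonormal coordinates. Let $b(p)$ be the upper left $n\times n$ block of $a$, evaluated at $(p,-1)/\sqrt{1+|p|^2}$. Where $f_y<0$, the leaves are graphs $y=g(x)$ with
\begin{equation}\label{local graph}
Dg=p:=-D_xf/f_y,\qquad b(Dg):D^2g=0 .
\end{equation}
Set $q(x)=\frac12\langle b(0)^{-1}x,x\rangle$, so that $|x|^2/(2\Lambda)\le q(x)\le\Lambda|x|^2/2$.

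\begin{lemma}\label{paraboloids}
There are $\tau\in(0,1]$ and $K$, depending only on $n$ and $\Lambda$, with the following property. Let $\kappa,t>0$ satisfy $\kappa t\le\tau$, and let $0<y_0\le t$. For $-t\le s<y_0$ put
\[
T(\xi,s)=\{(x,y):s+\kappa q(x-\xi)\le y\le y_0\}.
\]
Let $f$ be a foliation of a neighbourhood of a measurable set $E$. Let $Z$ be a measurable set of pairs $(\xi,s)$ for each of which $T(\xi,s)\subset E$, $f\le0$ on $T(\xi,s)\cap\{y=y_0\}$, and $f>0$ somewhere in $T(\xi,s)$. Then
\[
\int_Ze^{K\kappa s}\,d\xi\,ds\le\int_{E\cap\{f>0\}}e^{K\kappa y}\,dx\,dy .
\]
\end{lemma}

\begin{proof}
After a linear change of the $x$ variables, which multiplies both sides by the same factor, $q(x)=|x|^2/2$. Equation \eqref{local graph} then gives $|\Delta g|\le C|p||D^2g|$.

For $(\xi,s)\in Z$, the maximum of $f$ on $T(\xi,s)$ is positive. It is attained at a point $(x,y)$ of the paraboloid with $y<y_0$. There $f_y<0$, and the leaf touches the paraboloid from below, so that
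\[
p=\kappa(x-\xi),\qquad |p|^2=2\kappa(y-s)\le4\tau,\qquad H:=D^2g/\kappa\le I .
\]
Thus $(\xi,s)$ is the image of $(x,y)$ under the $C^1$ map
\[
\Psi(x,y)=\big(x-p/\kappa,\ y-|p|^2/(2\kappa)\big),
\]
defined on $\{f_y<0\}$. Subtract $p_i$ times the $i$th row of $D\Psi$ from its last row, for $i\le n$. The last row becomes $(-p,1)$. Since $D^2g=D_xp+p_y\otimes p$, we find $\det D\Psi=\det(I-H)$.

Choose $\tau$ so small that $|\trace H|\le C|p||H|\le|H|/2$. The eigenvalues of $H$ are at most $1$, so $|H|\le2n-\trace H$, and hence $|H|\le4n$. For $-4n\le\mu\le1$ we have $1-\mu\le\exp(-\mu-c\mu^2)$. By the Cauchy--Schwarz inequality,
\[
0\le\det(I-H)\le\exp\big(C|p||H|-c|H|^2\big)\le\exp\big(K|p|^2/2\big)=e^{K\kappa(y-s)}
\]
for a suitable $K$. So $e^{K\kappa s}|\det D\Psi|\le e^{K\kappa y}$ at every contact point, and the area formula finishes the proof.
\end{proof}

We say that closed subsets $S_k$ of an open set \emph{converge} to $S$ if every point of $S$ is a limit of points of $S_k$, and every accumulation point of such points belongs to $S$. Every sequence has a convergent subsequence, and we pass to subsequences without comment.

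The next lemma shows that a flat leaf is smooth. Its main content is that the leaf has only one sheet.

\begin{lemma}\label{flat}
There are $\eps_0,\alpha>0$ with the following property. Let $f$ be a foliation of $B_1$ with $f(0)=0$, and suppose that $\{f=0\}\subset\{|y|\le\eps\}$ for some $\eps\le\eps_0$. Then in $\{|x|<1/4,\ |y|<1/4\}$ the set $\{f=0\}$ is the graph of a function $g$ on $D_{1/4}$ with $\|g\|_{C^{2,\alpha}}\le C\eps$.
\end{lemma}

\begin{proof}
By Lemma \ref{density}, $f$ has opposite signs on the two sides of the slab when $\eps_0$ is small. We may take $f<0$ above it. We claim that for some $\theta=\theta(n,\Lambda)\in(0,1/2)$, and $\eps_0$ small, there is a unit vector $e$ within $C\eps$ of the $y$ direction such that
\begin{equation}\label{improvement}
\{f=0\}\cap B_\theta\subset\{|\langle X,e\rangle|\le\eps\theta/2\}.
\end{equation}

Consider foliations $f_k$ with $\eps_k\to0$ and $b_k(0)\to b$. Over $D_{1/2}$, the sets $\{(x,y/\eps_k):f_k(x,y)=0\}$ converge to a closed subset of $D_{1/2}\times[-1,1]$ that meets every vertical line. Let $G_+(x)$ and $G_-(x)$ be its highest and lowest points over $x$. These functions are upper and lower semicontinuous respectively.

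If a smooth function $\varphi$ touches $G_+$ strictly from above, then a vertical translate of the graph of $\eps_k\varphi$ touches $\{f_k=0\}$ from above at a nearby point. There $f_k$ is decreasing in $y$, and \eqref{local graph} gives $b:D^2\varphi\ge0$ in the limit. So $G_+$ is subharmonic for the operator $b:D^2$. Likewise $G_-$ is superharmonic.

Let $\rho<1/2$, and let $\sigma>0$ be small. Apply Lemma \ref{paraboloids} with $t=y_0=2\eps_k$ and $\kappa=\eps_k/\sigma^2$. The weights tend to $1$, and for $\xi\in D_\rho$ the sets $T(\xi,s)$ lie in $E_k=D_{\rho+C\sigma}\times[-2\eps_k,2\eps_k]$. If $-2\le s<G_+(\xi)$, then for large $k$ the set $T(\xi,\eps_ks)$ contains a zero of $f_k$ in its interior, and so meets $\{f_k>0\}$. By Fatou's lemma,
\[
\int_{D_\rho}(G_++2)\le\liminf\eps_k^{-1}|E_k\cap\{f_k>0\}| .
\]
The same argument for $-f_k(x,-y)$ gives
\[
\int_{D_\rho}(2-G_-)\le\liminf\eps_k^{-1}|E_k\cap\{f_k<0\}| .
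\]
Add these and let $\sigma\to0$, to find $\int_{D_\rho}(G_+-G_-)\le0$. Hence $G_+=G_-$ almost everywhere, and then everywhere by the mean value inequalities. This common function $G$ solves $b:D^2G=0$, with $|G|\le1$ and $G(0)=0$. So $|DG(0)|\le C$ and $|G(x)-DG(0)\cdot x|\le C|x|^2$. Taking $C\theta\le1/4$, we obtain \eqref{improvement} for large $k$, which proves the claim.

Iterating \eqref{improvement} at each zero $X\in B_{3/4}$ shows that $\nu(X)$ is within $C\eps$ of the vertical. It also gives $|\langle X'-X,\nu(X)\rangle|\le C\eps|X'-X|^{1+\alpha}$ for all zeros $X'\in B_{3/4}$. Since $f$ changes sign on each vertical line, the zero set is a graph over $D_{1/2}$, with $C^{1,\alpha}$ norm at most $C\eps$. Schauder estimates for \eqref{local graph} complete the proof.
\end{proof}

A \emph{limit leaf} in an open set $U$ is a limit $\Sigma$ of sets $\{f_k=0\}$, where the $f_k$ are foliations whose domains eventually contain every compact subset of $U$. The coefficients may vary with $k$. By a diagonal argument, limits of limit leaves are limit leaves. Along a subsequence, each component of $U\setminus\Sigma$ has a \emph{sign}: the sign of $f_k$, for large $k$, on any given compact subset of it.

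A \emph{blow-up} of $\Sigma$ at $X$ is a limit of $\lambda_i(\Sigma-X)$ with $\lambda_i\to\infty$. The family of blow-ups at $X$ is closed under taking limits and under further blow-up at the origin. We call $X\in\Sigma$ \emph{regular} if some blow-up at $X$ is a hyperplane. Flatness in a fixed ball passes to nearby sets, so Lemma \ref{flat} has two consequences.
\begin{enumerate}
\item[(R1)] Near a regular point, $\Sigma$ is a $C^2$ hypersurface, and the sets $\{f_k=0\}$ are single graphs converging to it in $C^2$.
\item[(R2)] Suppose limit leaves $\Sigma_i$ converge to $\Sigma$, and $X_i\in\Sigma_i$ converge to a regular point of $\Sigma$. Then $X_i$ is a regular point of $\Sigma_i$ for large $i$.
\end{enumerate}

A closed set $S\subset U$ is \emph{saddle} if, whenever the restriction to $S$ of a $C^2$ function $\psi$ has a local maximum at $X$, there are $\nu$ and $a\in\mathcal A(\nu)$ with
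\begin{equation}\label{saddle}
a\,D\psi(X)=0,\qquad a:D^2\psi(X)\le0 .
\end{equation}
Leaves are saddle by \eqref{ambient}. Limits of saddle sets are saddle, as one sees by subtracting $|\cdot-X|^4$ from $\psi$ to make the maximum strict. In particular, limit leaves are saddle.

\begin{lemma}\label{barrier}
Let $S$ be a saddle set.
\begin{enumerate}
\item[(a)] Suppose $S$ is defined in a neighbourhood of $\overline{D_1}\times\{0\}$, that $0\notin S$, and that $S\subset\{y\ge0\}$ near each point of $D_1\times\{0\}$. Then $S$ misses $\{0\le y<\eps(1-|x|)\}$ for some $\eps>0$.
\item[(b)] Let $\Pi$ be a connected open piece of a hyperplane. Suppose that near each point of $\Pi$, the set $S$ has no points strictly on a given side of $\Pi$. Then $S$ either contains $\Pi$ or misses it.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $r_0$ so that $S$ misses $\{|x|\le r_0,\ 0\le y\le r_0\}$. Let $\phi=|x|^{-\beta}-1$, with $\beta\ge1$ so large that $b:D^2\phi>0$ whenever $b$ has eigenvalues in $[(2\Lambda)^{-1},\Lambda]$. Take $\eps$ small, and suppose that $\eps\phi(x)-y$ is positive somewhere on the compact set
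\[
S\cap\{r_0\le|x|\le1,\ 0\le y\le\eps\phi(x)\}.
\]
Its maximum is then attained where $r_0<|x|<1$, and is a local maximum on $S$. The vector $\nu$ in \eqref{saddle} is parallel to $(\eps D\phi,-1)$, and so is almost vertical. The upper left block $b$ of $a$ therefore has eigenvalues in the range above, and $b:D^2\phi\le0$ is a contradiction. As $\phi\ge1-|x|$, the result follows.

(b) By (a), an open disc with closure in $\Pi$ misses $S$ if its centre does. So $\Pi\setminus S$ is both open and closed in $\Pi$.
\end{proof}

Finally we need convex bodies in the upper half-space that look flat on the scale of the height. For $j\ge1$ let
\[
L_j=\{e^{-j}\le y\le e^j,\ |x|\le\varrho(y)\},\qquad
\varrho'(y)=-\frac{\log y}{\sqrt{j^2-\log^2y}},\qquad\min\varrho=je^j .
\]
This is a compact convex body with $C^1$ boundary. Its outward normal is
\begin{equation}\label{lens normal}
\Big(\sqrt{1-j^{-2}\log^2y}\ \frac{x}{|x|},\ j^{-1}\log y\Big),
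\end{equation}
and $|x|\ge jy$ wherever the first entry is non-zero. By a \emph{rescaling} we mean a map $X\mapsto\lambda X+(\xi,0)$ with $\lambda>0$. We write $o=(0,1)$.

\begin{lemma}\label{lens}
Let $X_j\in\partial L_j$, and let $\Phi_j$ be the rescaling that takes $X_j$ to $o$. Suppose the outward normals at $X_j$ converge to $e$, and let $H=\{\langle X-o,e\rangle<0\}$. Then every compact subset of $H\cap\{y>0\}$ lies in the interior of $\Phi_j(L_j)$ for large $j$.
\end{lemma}

\begin{proof}
By \eqref{lens normal}, the normal of $\partial\Phi_j(L_j)$ tends to $e$ uniformly on compact subsets of $\{y>0\}$. Let $Y$ belong to the given compact set. For large $j$ the segment from $o$ to $Y$ starts into the interior of $\Phi_j(L_j)$. If it met the boundary again, the normal $e'$ there would satisfy $\langle Y-o,e'\rangle\ge0$. This is impossible, since $e'\to e$.
\end{proof}

\section{The Harnack inequality and the half-space theorem}

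Both theorems follow from a rigidity property of limit leaves. We write $P=\{y=0\}$.

\begin{proposition}\label{one side}
There is $c>0$ with the following property. Let $\Sigma$ be a limit leaf in $B_r$ with $0\in\Sigma$. Suppose that $\Sigma\subset\{y\le0\}$ near each point of $P\cap B_r$. Then $\Sigma\cap B_{cr}=P\cap B_{cr}$, and the two components of $B_{cr}\setminus P$ have opposite signs.

In particular, a limit leaf in $\R^{n+1}$ that lies in a closed half-space and meets its boundary is equal to that boundary.
\end{proposition}

\begin{proof}
By Lemma \ref{barrier}(b), $P\cap B_r\subset\Sigma$. We first show that the part of $\Sigma$ below $P$ is too sparse to look like a hypersurface, and then that it is empty near the origin.

\smallskip\noindent
\emph{Step 1. There are $c_0$ and $C_0$ such that, if $|x_0|\le r/2$ and $0<2t\le\ell\le c_0r$, the box
\[
\{|x-x_0|<\ell,\ -2t<y<-t\}
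\]
contains at most $C_0(\ell/t)^{n-2}$ points of $\Sigma$ with mutual distances greater than $t$.}

Move the origin to $(x_0,0)$. Put $\kappa=\tau/(4t)$ and $\delta=t^2/(\Lambda\ell^2)\le1/4$. With $q$ the quadratic form belonging to $f_k$, let
\[
E(\theta,\sigma)=\{-4t+\theta\kappa q(x)\le y\le\sigma\}.
\]
For $0<\sigma\le t$, the set $E=E(\delta,\sigma)$ contains the ball $B_{t/2}(X)$ for every $X$ in the box. It lies over $\overline{D_{C\ell}}$, and so is compactly contained in the original ball if $c_0$ is small.

Fix $0<\sigma\le t^3/\ell^2$ so small that $\Sigma$ misses $\overline{D_{C\ell}}\times\{\sigma\}$. For large $k$ the function $f_k$ has one sign on this disc, and we may take it to be negative.

We apply Lemma \ref{paraboloids}, with $4t$ in place of $t$, with $y_0=\sigma$, and with
\[
Z=E\big(\delta/(1-\delta),-\sigma\big)\subset E .
\]
Let $(\xi,s)\in Z$. Since $q(x-\xi)-\delta q(x)\ge-\frac{\delta}{1-\delta}q(\xi)$, we have $T(\xi,s)\subset E$. Also $T(\xi,s)$ contains a ball about $(\xi,0)\in\Sigma$, of radius independent of $\xi$, $s$ and $k$. So for large $k$ every such set meets $\{f_k>0\}$, and the lemma gives
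\[
\int_Ze^{K\kappa y}\le\int_{E\cap\{f_k>0\}}e^{K\kappa y}.
\]
Subtract both sides from $\int_Ee^{K\kappa y}$. The weight lies between $e^{-K}$ and $e^K$, and $|E(\delta/(1-\delta),0)|=(1-\delta)^{n/2}|E(\delta,0)|$. We obtain
\[
|E\cap\{f_k\le0\}|\le C|E\setminus Z|\le C(\delta t+\sigma)\ell^n\le Ct^3\ell^{n-2}.
\]
On the other hand, the balls $B_{t/2}(X)$ about the separated points are disjoint. For large $k$, each contains a subset of $\{f_k<0\}$ of volume $ct^{n+1}$, by Lemma \ref{density}. This proves Step 1.

\smallskip\noindent
\emph{Step 2. There is $c_1>0$ such that $\Sigma$ has no points below $P$ in $B_{c_1r}$.}

Otherwise there are limit leaves as in the statement, with $r=1$, containing points below $P$ that tend to the origin. Reflect in $P$, and rescale so that these points go to $o$. In the limit we obtain a saddle set $S$ in $\{y>0\}$, with $o\in S$.

By Step 1, $S$ is \emph{sparse}: for all $x_0$ and all $\ell\ge2t>0$, the box $\{|x-x_0|<\ell,\ t<y<2t\}$ contains at most $C_0(\ell/t)^{n-2}$ points of $S$ with mutual distances greater than $t$. Sparseness is preserved by rescalings and by limits.

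Fix $j$. For large $\ell$, the set $S\cap\{|x|<\ell,\ e^{-j}\le y\le e^j\}$ is covered by $O(\ell^{n-2})$ balls of radius $e^j$. The same region contains at least a constant times $\ell^n$ disjoint horizontal translates of $L_j$, so one of them misses $S$. Move it continuously, through rescalings of $L_j$, until it first meets $S$. Then its interior misses $S$ and its boundary contains a point of $S$.

Rescale this point to $o$, and let $j\to\infty$. By Lemma \ref{lens}, we obtain a sparse saddle set that contains $o$ and misses $H\cap\{y>0\}$, where $H$ is an open half-space with $o\in\partial H$. By Lemma \ref{barrier}(b) this set contains $\partial H\cap\{y>0\}$, and hence an $(n-1)$-plane at height $1$. The box with $x_0=0$ and $t=2/3$ then contains at least $c\ell^{n-1}$ separated points. For large $\ell$ this contradicts sparseness.

\smallskip\noindent
\emph{Step 3.} In $B_{c_1r}$ the hypotheses now hold with $y$ replaced by $-y$. Applying Step 2 again, we find that $\Sigma$ coincides with $P$ in $B_{c_1^2r}$. The two half-balls have opposite signs by Lemma \ref{density}. The last assertion follows on letting $r\to\infty$.
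\end{proof}

\begin{proof}[Proof of Theorem \ref{harnack}]
By scaling, take $R=1$. We claim that $|Du|+|D^2u|\le1$ in $D_{3/4}$ if $\eps$ is small.

If not, there are solutions $u_k\ge0$ in $D_1$ violating this bound, with $\inf_{D_{1/2}}u_k\to0$. Their graphs converge to a limit leaf $\Sigma$ in $D_1\times\R$, which lies in $\{z\ge0\}$ and meets $D_1\times\{0\}$. By Lemma \ref{barrier}(b), $\Sigma$ contains this disc. By Proposition \ref{one side}, it coincides with the disc near each point of the disc. So by (R1), near $\overline{D_{3/4}}\times\{0\}$ the graph of $u_k$ is the graph of a function tending to zero in $C^2$. That function can only be $u_k$, which is a contradiction.

In $D_{3/4}$ we may therefore regard \eqref{eq} as a linear uniformly elliptic equation with Lipschitz coefficients. The Harnack inequality \cite[Corollary 9.25]{GT} bounds $\sup_{D_{5/8}}u$ by $C\inf_{D_{1/2}}u$. The interior Schauder estimate then bounds $|Du|$ in $D_{1/2}$ by the same quantity.
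\end{proof}

\begin{proof}[Proof of Theorem \ref{halfspace}]
If no $\eps$ has the stated property, there are non-affine entire solutions whose graphs $\M_k$ satisfy
\[
\langle X,e_k\rangle\le|X|/k+C_k\quad\text{on }\M_k,
\]
for some unit vectors $e_k$ and constants $C_k$. Translate so that the origin is a point of $\M_k$ at which $h\ne0$. Then dilate by a small factor, so that $C_k\le1/k$ and $|h(0)|\ge1$.

The $\M_k$ converge to a limit leaf in $\R^{n+1}$, which contains the origin and lies in a half-space $\{\langle X,e\rangle\le0\}$. By Proposition \ref{one side} it is a hyperplane. By (R1) the curvature of $\M_k$ at the origin tends to zero, a contradiction.
\end{proof}

\section{Interior estimate for the curvature}

To prove Theorem \ref{curvature} we shall show that the points where $v$ is almost maximal converge to a saddle subset of a limit leaf. The first three lemmas show that such a subset contains a regular point, and that flatness near one point spreads to the whole leaf.

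A \emph{wedge} is an open set congruent to $V_0\times\R^{n-1}$, where $V_0\subset\R^2$ is a sector of angle in $(0,\pi]$. Its \emph{edge} is $\{0\}\times\R^{n-1}$, and its two \emph{faces} are the open half-hyperplanes that bound it.

\begin{lemma}\label{wedge}
If a limit leaf in $\R^{n+1}$ contains the origin and misses a wedge whose edge passes through the origin, then the origin is a regular point.
\end{lemma}

\begin{proof}
Among all blow-ups $\Sigma$ at the origin, and all wedges $V$ with the given edge that miss $\Sigma$, choose a pair for which the angle of $V$ is largest. It exists by compactness. If the angle is $\pi$, then $\Sigma$ is a hyperplane by Proposition \ref{one side}, as required. We suppose that the angle is less than $\pi$ and derive a contradiction.

Both faces of $V$ lie in $\Sigma$. Otherwise, by Lemma \ref{barrier}(b), $\Sigma$ misses one of them. Apply Lemma \ref{barrier}(a) to a unit disc in that face whose boundary passes through the origin. It shows that any blow-up of $\Sigma$ at the origin misses a wider wedge, contrary to our choice.

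Now apply Proposition \ref{one side} at each point of the two faces, with $r$ equal to the distance to the edge. It shows that $V$ is flanked on each side by a wedge that misses $\Sigma$ and has the opposite sign. So we can choose coordinates, and numbers $0<\mu_0<\mu_1<\mu_2$, such that
\[
V=\{|x_1|<\mu_0y\}\ \text{ is positive},\qquad
\{\mu_0y<|x_1|\le\mu_2y\}\ \text{ is negative}.
\]
Let $W=\{|x_1|\le\mu_2y\}$, and let $R_j=j\max_{L_j}|X|$. For each $j$, choose $k$ so large that $f_k$ is defined on $B_{2R_j}$, is positive at $o$, and is negative on
\begin{equation}\label{negative set}
\{\mu_1y\le|x_1|\le\mu_2y,\ y\ge e^{-2j},\ |X|\le R_j\}.
\end{equation}
The maximum $\lambda_j$ of $f_k$ on $L_j\cap W$ is positive. It is attained at a point $X_j\in\partial L_j$ with $|x_1|<\mu_1y$. By \eqref{lens normal}, the $x_1$ component of the normal to $L_j$ at $X_j$ is at most $\mu_1/j$ in size.

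Rescale $X_j$ to $o$, as in Lemma \ref{lens}. This moves $W$ by a bounded amount in the $x_1$ direction, so its images converge to a translate $W^*$, with $o$ in its interior. The leaves $\{f_k=\lambda_j\}$ converge to a saddle set $\Sigma^*$ that contains $o$ and misses $H\cap\operatorname{int}W^*$. By Lemma \ref{barrier}(b), $\Sigma^*$ contains $\partial H\cap\operatorname{int}W^*$.

The hyperplane $\partial H$ contains the line through $o$ in the $x_1$ direction. So $\Sigma^*$ contains a point that has a fixed neighbourhood lying in the rescaled set \eqref{negative set}, for all large $j$. But $f_k<0<\lambda_j$ on that set, which is the contradiction we sought.
\end{proof}

\begin{lemma}\label{continuation}
If a limit leaf $\Sigma$ in $\R^{n+1}$ coincides with a hyperplane $P$ near one point of $P$, then $\Sigma=P$.
\end{lemma}

\begin{proof}
Let $D\subset P$ be the largest open disc, centred at that point, such that $\Sigma=P$ near each point of $D$. Suppose that $D\ne P$, and let $X\in\partial D$. By Proposition \ref{one side}, $\Sigma$ misses the set
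\[
\{x\in D,\ 0<y<c\dist(x,\partial D)\}.
\]
So any blow-up at $X$ misses a wedge with edge through the origin, and $X$ is regular by Lemma \ref{wedge}.

By (R1), $\Sigma$ is near $X$ the graph over $P$ of a $C^2$ function $g$, which vanishes on $D$. It solves $b(Dg):D^2g=0$, where $b$ is a uniform limit of the coefficients in \eqref{local graph}. This is a linear elliptic equation with Lipschitz coefficients. A solution of such an equation on a connected open set vanishes identically if it vanishes on an open subset \cite{AKS}. Hence $\Sigma=P$ near $X$.

This holds at every point of $\partial D$, contradicting maximality. So $D=P$, and Proposition \ref{one side} with $r\to\infty$ gives $\Sigma=P$.
\end{proof}

\begin{lemma}\label{regular point}
Let $\Sigma$ be a limit leaf in $\R^{n+1}$. Every non-empty saddle set $S\subset\Sigma$ contains a regular point of $\Sigma$.
\end{lemma}

\begin{proof}
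Suppose first that $S$ contains the hyperplane $P=\{y=0\}$. We show that $P$ contains a regular point.

Let $R_j$ be as in the proof of Lemma \ref{wedge}. Choose $k=k(j)$ so large that $f_k$ is defined on $B_{2R_j}$, and every point of $\Sigma\cap B_{R_j}$ is within $e^{-j}/j$ of a zero of $f_k$. Changing the sign of $f_k$ if necessary, we have $\lambda_j=\max_{L_j}f_k\ge0$. This maximum is attained at some $X_j\in\partial L_j$.

Rescale $X_j$ to $o$. The images of $\Sigma$ converge to a limit leaf $\Sigma'\supset P$. The images of $\{f_k=\lambda_j\}$ converge to a limit leaf $\Sigma^*$ in $\R^{n+1}$, which contains $o$ and, by Lemma \ref{lens}, misses $H\cap\{y>0\}$. By Proposition \ref{one side}, $\Sigma^*$ coincides with $\partial H$ near $o$. By Lemma \ref{continuation}, $\Sigma^*=\partial H$.

For the foliations $f_k-\lambda_j$, the half-space $H$ is negative, and so the opposite open half-space is positive. On compact subsets of the latter, the rescaled $f_k$ therefore exceeds $\lambda_j\ge0$ for large $j$. By the choice of $k(j)$, $\Sigma'$ misses this half-space.

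A limit of $\lambda\Sigma'$ as $\lambda\to0$ then contains $P$ and lies in a half-space whose boundary passes through the origin. By Proposition \ref{one side}, it equals $P$. Since it is a limit of rescalings of $\Sigma$, (R2) shows that $\Sigma$ has a regular point on $P$.

In general we may assume $S\ne\R^{n+1}$. Then some open ball misses $S$ and has a point $X\in S$ on its boundary. Blow up $S$ and $\Sigma$ at $X$ along the same sequence. The blow-up of $S$ lies in a half-space and meets its boundary, so it contains that hyperplane by Lemma \ref{barrier}(b). By the first part, it contains a regular point of the blow-up of $\Sigma$. The conclusion follows from (R2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{curvature}]
Write $V(r)=\sup_{\M\cap B_r(X_0)}v$. We claim that there is $A=A(n,\Lambda)\ge2$ such that, for $Ar\le R$,
\begin{equation}\label{claim}
V(Ar)\le(1+A^{-1})V(r)\quad\Longrightarrow\quad|h(X_0)|\le1/r .
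\end{equation}

If not, then after translating and dilating there are graphs $\M_k$ over $D_k$, passing through the origin, with $|h(0)|>1$ and $V(k)\le(1+1/k)V(1)$. They converge to a limit leaf $\Sigma$ in $\R^{n+1}$. With $m$ from Lemma \ref{gradient function}, put $w_k=(v/V(k))^m$. On $\M_k\cap B_k$ we have
\begin{equation}\label{w}
0<w_k\le1,\qquad\LL w_k\ge c|h|^2w_k,
\end{equation}
and $\sup_{\M_k\cap B_1}w_k\to1$. We may assume that the sets $\{(X,w_k(X)):X\in\M_k\cap B_k\}$ converge. Let $S$ be the set of points $X$ for which $(X,1)$ belongs to their limit. It is a non-empty closed subset of $\Sigma$.

We check that $S$ is saddle. Suppose $\psi|_S$ has a local maximum at $X$, which we may take to be strict on a closed ball $\overline B$ about $X$. Choose $X_k\in\M_k$ with $X_k\to X$ and $w_k(X_k)\to1$. Choose $\mu_k\to\infty$ so slowly that $\mu_k(1-w_k(X_k))\to0$. Let $Y_k$ maximise $\psi-\mu_k(1-w_k)$ on $\M_k\cap\overline B$.

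The maximum is at least $\psi(X)-o(1)$. So $w_k(Y_k)\to1$, and every accumulation point $Y$ of the $Y_k$ lies in $S$ and satisfies $\psi(Y)\ge\psi(X)$. Hence $Y_k\to X$. At $Y_k$, by \eqref{ambient} and \eqref{w},
\[
0\ge\LL(\psi+\mu_kw_k)\ge a_k(\nu):D^2\psi .
\]
In the limit we get $\nu$ and $a\in\mathcal A(\nu)$ with $a:D^2\psi(X)\le0$. The function $\psi+\mu(\psi-\psi(X))^2$ also has a local maximum on $S$ at $X$. Applying the same argument to it and letting $\mu\to\infty$, we obtain a matrix satisfying both conditions in \eqref{saddle}.

By Lemma \ref{regular point}, $S$ contains a regular point $X$ of $\Sigma$. Near $X$, the $\M_k$ are graphs over the tangent plane of $\Sigma$, converging in $C^2$. In these coordinates $\LL$ is uniformly elliptic with bounded coefficients. The functions $1-w_k$ are non-negative supersolutions, and they tend to zero at points converging to $X$. By the weak Harnack inequality \cite[Theorem 9.22]{GT}, they tend to zero in measure near $X$. So $S$ contains a neighbourhood of $X$ in $\Sigma$.

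Let $Y$ be a point of this neighbourhood, and let $\eta>0$. The functions $w_k-\eta|\cdot-Y|^2$ have local maxima on $\M_k$ at points converging to $Y$, along which $w_k\to1$. At these points \eqref{ambient} and \eqref{w} give $c|h|^2w_k\le2n\Lambda\eta$. Letting $k\to\infty$ and then $\eta\to0$, we see that the second fundamental form of $\Sigma$ vanishes at $Y$.

Thus $\Sigma$ is flat near $X$, and by Lemma \ref{continuation} it is a hyperplane. By (R1) the curvature of $\M_k$ at the origin tends to zero. This contradiction proves \eqref{claim}.

Now let $\Theta=V(R)/v(X_0)$, which we may assume to be finite. If the hypothesis of \eqref{claim} fails for each of the radii $r=A^{-1}R,\dots,A^{-i}R$, then $\Theta\ge(1+A^{-1})^i$. It therefore holds for $r=A^{-i}R$ with some $i\le1+\log\Theta/\log(1+A^{-1})$. This gives
\[
|h(X_0)|\le\frac{A^i}{R}\le\frac AR\,\Theta^N,\qquad N=\frac{\log A}{\log(1+A^{-1})}.
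\]

For an entire solution with the stated growth, $\Theta^N=o(R)$ at each fixed $X_0$. Letting $R\to\infty$ shows that $h\equiv0$, and so $u$ is affine.
\end{proof}

\end{document}
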